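\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\tr{\operatorname{tr}}\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}
\def\osc{\operatorname{osc}}\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\ee{\mathbb E}\def\pp{\mathbb P}\def\rr{\mathbb R}
\def\e{\mathrm e}\def\i{\mathrm i}\def\d{\,\mathrm d}\def\eps{\varepsilon}
\def\C{\mathcal C}\def\F{\mathcal F}\def\B{\mathcal B}\def\N{\mathcal N}
\def\lo{\mathrm{lo}}\def\hi{\mathrm{hi}}\def\md{\mathrm{mid}}

\begin{document}
\title{The CLT for Wigner matrices below the $H^{1/2}$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
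We study $\tr\varphi(H)$ for real symmetric Wigner matrices $H$ and test functions $\varphi$, supported in the bulk, that may be too rough for the variance to stay bounded. We prove that the fluctuations are asymptotically Gaussian for every H\"older function, of any exponent, and every entry distribution with finite moments, random signs included. For smooth entry distributions the same holds for every bounded measurable function outside $H^{1/2}$. When the variance diverges it is universal and is given by the form factor of the GOE. This settles a conjecture of Landon and Sosoe, after a necessary correction to its normalization.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be a Wigner matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$. Their empirical distribution approaches the semicircle density $\rho(x)=(2\pi)^{-1}\sqrt{(4-x^2)_+}$. The subject of this paper is the fluctuation
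\[
\N_N(\varphi):=\tr\varphi(H)-\ee\tr\varphi(H)
\]
of a linear statistic. For smooth $\varphi$ it converges to a centered Gaussian with variance
\begin{equation}\label{eq:V}
V_H(\varphi)=\frac12\sum_{k\ge1}kc_k^2+\frac{s_4}2c_2^2,\qquad c_k=\frac1\pi\int_{-\pi}^{\pi}\varphi(2\cos\theta)\cos(k\theta)\d\theta,
\end{equation}
where $s_4\ge-2$ is the fourth cumulant of $\sqrt NH_{12}$. If $\varphi$ is supported in $(-2,2)$, this expression is finite exactly when $\varphi\in H^{1/2}$.

Following Johansson \cite{Joh}, much work has gone into approaching this threshold from above. Shcherbina \cite{Shc} reached $H^{3/2+\eps}$, and Sosoe and Wong \cite{SW} reached $H^{1+\eps}$ for complex matrices. Kopel \cite{Kop} reached the threshold for the GUE. Landon and Sosoe \cite{LS} proved the CLT for $\varphi\in H^{1/2+\eps}$ supported in the bulk when the entries have smooth densities, and Zhang \cite{Zha} recently treated the Gaussian $\beta$-ensembles at the same regularity.

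Below the threshold the variance diverges. For determinantal processes the fluctuations remain Gaussian in great generality \cite{CL,Sos,BD}, and there are results for step functions of some Pfaffian processes \cite{WX}. For Haar unitary matrices, Diaconis and Evans \cite{DE} proved a CLT normalized by the truncated $H^{1/2}$ norm, when that norm varies slowly. For Wigner matrices, the results we know of concern particular singularities, such as the jump of an indicator function \cite{LS20,BM}.

Landon and Sosoe \cite[Section 1, footnote 1]{LS} conjectured that every test function satisfies a CLT once it is normalized by the $H^{1/2}$ norm of its first $N$ Fourier modes. They regarded this as out of reach beyond the Gaussian ensembles. They also regarded discrete entries as out of reach, even on the Sobolev scale above $H^{1/2}$. We address both problems.

\subsection{Statement of main results}

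\begin{defn}[Wigner matrices]
A Wigner matrix is a real symmetric $N\times N$ matrix $H$ whose entries $H_{ab}$, $a\le b$, are independent, such that $\sqrt NH_{ab}$ has law $\nu_o$ for $a<b$ and $\sqrt{N/2}\,H_{aa}$ has law $\nu_d$. The laws $\nu_o,\nu_d$ have mean $0$, variance $1$ and finite moments of all orders.
\end{defn}

\begin{defn}[Smooth Wigner matrices \cite{LS}]
We call $H$ smooth if $\nu_o$ and $\nu_d$ are sub-Gaussian and have positive smooth densities whose logarithms have polynomially bounded derivatives of every order.
\end{defn}

Fix $\kappa>0$ and put $I_\kappa=[-2+\kappa,2-\kappa]$. Let $\F$ be the set of Borel functions supported in $I_\kappa$ with $|\varphi|\le1$. Write $\hat\varphi(\xi)=\int\e^{\i\xi x}\varphi(x)\d x$ and $\osc_\delta\varphi(x)=\sup_{|y-x|<\delta}|\varphi(y)-\varphi(x)|$. The form factor of the GOE is the even function
\[
\mathsf K(\tau)=2\tau-\tau\log(1+2\tau)\quad(0\le\tau\le1),\qquad \mathsf K(\tau)=2-\tau\log\frac{2\tau+1}{2\tau-1}\quad(\tau\ge1).
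\]
With $F(x)=\int_{-2}^x\rho$, define
\[
Q_N(\varphi)=N\int_\rr\mathsf K(\tau/N)\Big|\int\e^{2\pi\i\tau F(x)}\varphi(x)\rho(x)\d x\Big|^2\d\tau,\qquad D_N(\varphi)=\int_\rr\min(|\xi|,N)|\hat\varphi(\xi)|^2\d\xi .
\]
We will see that $1+Q_N\asymp1+D_N$ on $\F$. In particular, for a fixed $\varphi\in\F$ we have $Q_N(\varphi)\to\infty$ if and only if $\varphi\notin H^{1/2}$.

\begin{thm}\label{thm:main}
Let $H$ be a Wigner matrix and let $\varphi_N\in\F$ satisfy $Q_N(\varphi_N)\to\infty$. Assume one of the following.
\begin{enumerate}
\item[(i)] There is an $A>0$ such that $\int\osc_\delta\varphi_N(x)\d x\le N^A\delta^{1/A}$ for all $\delta\in(0,1)$ and all large $N$.
\item[(ii)] $H$ is smooth.
\end{enumerate}
Then
\[
\frac{\tr\varphi_N(H)-N\int\varphi_N\rho}{Q_N(\varphi_N)^{1/2}}
\]
converges to a standard Gaussian, in distribution and with all moments.
\end{thm}

Condition (i) holds for H\"older functions of any exponent, for functions of bounded variation, and for indicators of sets whose boundary has upper box dimension less than $1$. It also allows $\varphi_N$ to oscillate at any polynomial frequency. Under (ii), the number of eigenvalues in any Borel subset of $I_\kappa$ of positive measure is asymptotically Gaussian.

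\begin{cor}\label{cor:holder}
Let $H$ be a Wigner matrix and let $\varphi\not\equiv0$ be H\"older continuous, with any positive exponent, and compactly supported in $(-2,2)$. Then $\N_N(\varphi)/\Var(\tr\varphi(H))^{1/2}$ converges in distribution to a standard Gaussian.
\end{cor}

The normalization conjectured in \cite{LS} is correct under the hypothesis of Diaconis and Evans. Let $\Sigma_\varphi(u)=\int_{|\xi|\le u}|\xi||\hat\varphi(\xi)|^2\d\xi$.

\begin{cor}\label{cor:DE}
Let $\varphi\in\F$ be fixed and assume (i) or (ii). If $\Sigma_\varphi$ is unbounded and slowly varying, then $\N_N(\varphi)/\Sigma_\varphi(N)^{1/2}$ converges in distribution to a centered Gaussian of variance $1/(2\pi^2)$.
\end{cor}

\noindent\textbf{Remark.} The conjectured normalization is wrong in general, because frequencies far above $N$ contribute. Let $K_j=2^{4^j}$ and $\varphi(x)=\chi(x)\sum_jK_j^{-1/8}\cos(K_jx)$, where $\chi$ is a small smooth bump function in the bulk. This function is H\"older continuous. At $N=K_j^{1/2}$ we have $\Sigma_\varphi(N)\le CK_j^{3/16}$, whereas $D_N(\varphi)\ge cK_j^{1/4}$.

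\medskip\noindent\textbf{Remark.} One cannot drop both (i) and (ii). If the entries take countably many values, then for all $N$ the eigenvalues lie in a single countable set $E$. For $\varphi=\mathbf 1_{I_\kappa\setminus E}$ we then have $\tr\varphi(H)=0$, although $Q_N(\varphi)\to\infty$.

\subsection{Methodology}

We split $\varphi$ at a frequency $N^{1+c}$ and treat the two ranges by different methods.

\paragraph{Sub-microscopic frequencies.} Resampling a few entries moves the eigenvalues by much less than their spacing. We show that it nevertheless equidistributes any fixed number of them, jointly, down to every polynomial scale. This holds even though a single discrete entry moves an eigenvalue by about $N^{-3/2}$.

The finer scales come from high-order terms of perturbation theory. We isolate the term of order $r$ by Weyl differencing, a higher-order form of the decoupling used in \cite{CTV}. The resulting multilinear form is dominated by a Gaussian one, which we restrict to a subspace where it is almost diagonal. This last step is an analogue of the monotonicity of analytic rank \cite{Lov}. Nearly degenerate eigenvalues are handled through the effective matrix of degenerate perturbation theory \cite{dC}. Earlier work on discrete symmetric matrices at such scales, for example \cite{NTV,Ngu,CJMS}, bounds small-ball probabilities from above. Here we need cancellation.

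\paragraph{Micro and mesoscopic frequencies.} Up to frequency $N^{1+c}$ we compare $H$ with a Gaussian divisible matrix by the Lindeberg method \cite{TV,EYYb}. Termwise bounds on the derivatives of $\tr\varphi(H)$ lose a power of $N$. Instead we bound these derivatives by values of the same statistic at finite-rank deformations of $H$. This closes a self-consistent estimate, in the spirit of \cite{KY}.

\paragraph{Gaussian divisible matrices.} We show that after the Ornstein--Uhlenbeck flow has run for time $N^{-\omega}$, the law of the spectrum depends on the initial data essentially only through $N^{O(\omega)}$ traces. The tool is the Harnack inequality of \cite{Wan}. Those traces are jointly Gaussian by Stein's method, compare \cite{LLW}. The spectrum is therefore that of a GOE matrix reweighted by a function of two traces.

\paragraph{The GOE.} A theorem of Purbhoo \cite{Pur} shows that the eigenvalues of the GOE form a limit of strongly Rayleigh processes in the sense of \cite{BBL}. The Laplace transform of a bounded linear statistic therefore has no zeros in a strip. The CLT follows by an argument of Eremenko and Fryntov \cite{EF}, which refines \cite{MS}.

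\subsection{Organization of paper}

Section \ref{sec:back} collects known results, and Section \ref{sec:tech} states the four estimates just described. They are proved in Sections \ref{sec:sub}--\ref{sec:goe} and combined in Section \ref{sec:main}. We treat only the real symmetric class and test functions supported in the bulk.

\section{Background}\label{sec:back}

A quantity is \emph{negligible} if it is $O(N^{-D})$ for $D$ as large as we please. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. The letter $G$ denotes a GOE matrix, $\zeta$ a standard Gaussian, and $\|\cdot\|_p$ the $L^p$ norm of a random variable. Let $E_{ab}=e_ae_b^T+e_be_a^T$.

\subsection{Local semicircle law and rigidity}

We call $H$ a Wigner matrix \emph{in the wide sense} if the laws of its entries may depend on $a,b,N$, with the same means and variances as before and uniformly bounded moments of each order. Let $R(z)=(H-z)^{-1}$, let $u_k$ be the unit eigenvectors, let $\gamma_k=F^{-1}(k/N)$, and let $m_{\rm sc}$ be the Stieltjes transform of $\rho$.

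\begin{thm}[\cite{EYY,EKYY,BK}]\label{thm:ll}
Let $H$ be a Wigner matrix in the wide sense and $\eps>0$. Then w.o.p., for all $a,b,k$ and all $|z|\le10$ with $\Im z\ge N^{-1/2}$,
\begin{gather}
|R_{ab}(z)-\delta_{ab}m_{\rm sc}(z)|\le N^\eps(N\Im z)^{-1/2},\label{eq:ll}\\
|\lambda_k-\gamma_k|\le N^{\eps-2/3}\min(k,N+1-k)^{-1/3},\qquad u_k(a)^2\le N^{\eps-1}.\label{eq:rig}
\end{gather}
\end{thm}

For a symmetric matrix $B$ with eigenpairs $(\lambda_k,u_k)$, put
\[
\Gamma(B)=\sup_{x\in\rr}\max_a\sum_k\frac{u_k(a)^2}{|\lambda_k-x-\i/N|}.
\]
By \eqref{eq:rig}, w.o.p.\ $\Gamma(H)\le N^\eps$, and no interval of length $1/N$ contains more than $N^\eps$ eigenvalues.

Suppose that $S$ has boundedly many nonzero entries, each of size $o(1/\Gamma(B))$. Then
\begin{equation}\label{eq:stab}
\Gamma(B+S)\le C\,\Gamma(B)\log N .
\end{equation}
Indeed, the resolvent identity bounds the resolvent entries of $B+S$ at height $1/N$ by $2\Gamma(B)$. Taking imaginary parts, the sum of $u_k(a)^2$ over any window of length $1/N$ is at most $C\Gamma(B)/N$. Summing over windows gives \eqref{eq:stab}.

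\subsection{The Ornstein--Uhlenbeck flow}

For the norm $|B|^2=\frac N2\tr B^2$, the matrix $G$ is a standard Gaussian vector. In particular $\tr g(G)-\ee\tr g(G)$ is sub-Gaussian, uniformly in $N$, when $g$ is Lipschitz. Put
\[
B_t=\e^{-t/2}B+\sqrt{1-\e^{-t}}\,G,\qquad P_tU(B)=\ee\, U(B_t).
\]
A function $U$ is \emph{spectral} if it is invariant under orthogonal conjugation. Then so is $P_tU$. We identify $x\in\rr^N$ with a diagonal matrix and let $\B(u)=\{x:|x-\gamma|\le u\}$. By \eqref{eq:rig}, the spectrum of a Wigner matrix lies in $\B(N^\eps)$ w.o.p.

\begin{lem}\label{lem:har}
Let $t=N^{-\omega}$ and let $U$ be spectral. Then $P_tU$ is Lipschitz with constant $t^{-1/2}\sup|U|$, and $|P_tU(x)|\le\exp(Ct^{-3})\|U(G)\|_2$ for $x\in\B(10/t)$.
\end{lem}
\begin{proof}
The laws of $x_t$ and $y_t$ are translates of one Gaussian measure. The Cameron--Martin formula gives the Lipschitz bound, and together with the Schwarz inequality it gives $|P_tU(x)|^2\le\exp(|x-y|^2/t)P_t(U^2)(y)$. Take for $y$ the spectrum of a GOE matrix and integrate over the event $y\in\B(1/t)$.
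\end{proof}

\subsection{Frequency cutoffs}

Let $\chi$ be a smooth even function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi_K$ be the Fourier multiplier $\chi(\xi/K)$. It is convolution with $k_K=Kk(K\cdot)$ for a Schwartz function $k$, so it is bounded on $L^\infty$.

If $\varphi\in\F$ and $K\ge N$, then $\Pi_K\varphi$ and its derivatives are negligible and rapidly decaying at any fixed distance from $I_\kappa$. We apply results stated for $\F$ to such functions without comment, after multiplying by a fixed cutoff and a constant, and decreasing $\kappa$.

\section{Main technical estimates}\label{sec:tech}

For $\varphi\in\F$ let
\[
m(\varphi)=\ee\tr\varphi(G),\qquad\sigma(\varphi)^2=\Var\tr\varphi(G),\qquad X_\varphi(B)=\frac{\tr\varphi(B)-m(\varphi)}{1+\sigma(\varphi)} .
\]
Let $p$ be an even integer. A family of pairs $(H,\varphi)$, with $N$ varying, is \emph{$p$-normal} if two conditions hold. First, $\|X_\varphi(H)\|_p$ is bounded on the family. Second, $\ee X_\varphi(H)^j\to\ee\zeta^j$ for $j\le p$ along every sequence in the family with $\sigma(\varphi)\to\infty$.

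\begin{thm}\label{thm:goe}
The following hold uniformly for $\varphi\in\F$.
\begin{enumerate}
\item[(a)] $\ee\exp(|X_\varphi(G)|/2)\le C$. If $\sigma(\varphi)\to\infty$, then $X_\varphi(G)$ converges in law to $\zeta$. It is then asymptotically independent of $(\tr g_j(G)-\ee\tr g_j(G))_{j=1,2}$ for any fixed $g_1,g_2\in C_c^\infty(\rr)$.
\item[(b)] $m(\varphi)=N\int\varphi\rho+O(1)$, $\sigma(\varphi)^2=Q_N+O(1+Q_N^{1/2})$, and $1+Q_N\asymp1+D_N$.
\end{enumerate}
\end{thm}

Apply Lemma \ref{lem:har} to the indicator of $\{|X_\varphi|>t^{-4}\}$ and use part (a). We find that if $W$ is independent of $G$ and its spectrum lies in $\B(1/t)$ w.o.p., then
\begin{equation}\label{eq:tail}
|X_\varphi(W_t)|\le t^{-4}\quad\text{w.o.p.}
\end{equation}

\begin{thm}\label{thm:gd}
Fix $p$. Let $W$ be a Wigner matrix in the wide sense with identically distributed off-diagonal entries. Let $t=N^{-\omega}$, where $\omega>0$ is small in terms of $p$ and the bound on the fourth moments. Then the pairs $(W_t,\varphi)$, $\varphi\in\F$, are $p$-normal.
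\end{thm}

\begin{thm}\label{thm:meso}
Fix $p$ and a Wigner matrix $H$. There is a $c>0$ such that, for any constants $C_j$, the pairs $(H,\varphi)$ with $\varphi\in\F$ and $\sup|\varphi^{(j)}|\le C_jN^{(1+c)j}$ for all $j$ are $p$-normal.
\end{thm}

Given $g>0$, cut $\{1,\dots,N\}$ between $i$ and $i+1$ whenever $\lambda_{i+1}-\lambda_i\ge g$. The pieces that contain an eigenvalue in $I_{\kappa/2}$ are called \emph{clusters}.

\begin{thm}\label{thm:sub}
Fix a Wigner matrix $H$, $c\in(0,1/4)$, $A\ge2$, $p$ and $D$. There are constants $\eps\in(0,c/2)$ and $M$, an event $\mathcal E$ determined by $H$ with $\pp[\mathcal E]\ge1-N^{-D}$, and a matrix $H'$ with the same law as $H$, such that the following hold on $\mathcal E$. Here $g=N^{-1-\eps}$, the clusters are those of $H$, the $\lambda_i'$ are the eigenvalues of $H'$, and $N$ is large.
\begin{enumerate}
\item[(a)] Every cluster has at most $M$ elements. Conditionally on $H$, w.o.p.\ $|\lambda_i'-\lambda_i|\le g/4$ for all $i$ in all clusters.
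\item[(b)] Let $\C_1,\dots,\C_l$, $l\le p$, be clusters, not necessarily distinct, and let $|\xi_j|\le N^A$. Suppose that $|\sum_{j:\C_j=\C}\xi_j|\ge N^{1+c}$ for some cluster $\C$. Then
\[
\Big|\ee\Big[\prod_{j=1}^l\sum_{i\in\C_j}\e^{\i\xi_j\lambda_i'}\,\Big|\,H\Big]\Big|\le N^{-D}.
\]
\end{enumerate}
\end{thm}

Let $n_I(H)$ be the number of eigenvalues in an interval $I$.

\begin{cor}\label{cor:weg}
Let $H$ be a Wigner matrix and fix $A$, $D$ and $\eps\in(0,1/5)$. The following hold for large $N$.
\begin{enumerate}
\item[(a)] $\ee\, n_I(H)\le N^{1+\eps}|I|$ for every interval $I\subset I_\kappa$ with $|I|\ge N^{-A}$.
\item[(b)] Let $w\ge0$ be bounded, negligible and rapidly decaying outside $I_\kappa$, with $\hat w$ supported in $[-N^A,N^A]$. Then
\[
\ee\sum_{i\ne j}w(\lambda_i)\mathbf 1\{|\lambda_i-\lambda_j|\le N^{-1-\eps}\}\le N^{1-\eps/2}\int w+N^{-D}.
\]
\end{enumerate}
\end{cor}

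\section{Sub-microscopic frequencies}\label{sec:sub}

\subsection{Overcrowding}

Let $H^{(a)}$ be $H$ with row and column $a$ removed. The next lemma is a variant of the arguments in \cite{NTV,Ngu}.

\begin{lem}\label{lem:over}
Fix $M\ge1$ and $\eps>0$. If $\theta=N|I|\in[N^{-1/4},1]$, then up to a negligible error
\[
\pp[n_I(H)>M]\le C_MN^\eps\theta^M\,\pp[n_I(H^{(1)})\ge M].
\]
\end{lem}
\begin{proof}
We may take $\eps$ small and assume that the eigenvectors of $H$ and of all $H^{(a)}$ satisfy \eqref{eq:rig}. Suppose $n_I(H)>M$, and let $(\lambda,u)$ be an eigenpair with $\lambda\in I$. At least $N^{1-\eps}/2$ indices $a$ satisfy $u(a)^2\ge1/(2N)$.

For such an $a$, let $b_a=\sqrt N(H_{ab})_{b\ne a}$. By interlacing, $H^{(a)}$ has at least $M$ eigenvalues in $I$. Let $v_1,\dots,v_M$ be the eigenvectors of the first $M$ of them. The eigenvalue equation for $u$ gives $N^{-1/2}|u(a)||v_k\cdot b_a|\le|I|$, so $|v_k\cdot b_a|\le2\theta$ for all $k$.

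The vector $b_a$ is independent of $H^{(a)}$. The $v_k$ are orthonormal with entries at most $N^{(\eps-1)/2}$, so the characteristic function of $(v_k\cdot b_a)_k$ is at most $\e^{-|s|^2/4}$ for $|s|\le1/\theta$. By Esseen's inequality, the conditional probability that $\max_k|v_k\cdot b_a|\le2\theta$ is at most $C_M\theta^M$. Sum over $a$ and apply Markov's inequality.
\end{proof}

\subsection{Effective matrices}

With $c,A,p,D$ as in Theorem \ref{thm:sub}, set
\begin{equation}\label{eq:par}
r=4\lceil A+1\rceil,\qquad\eps=\frac c{200r^2},\qquad\vartheta_0=N^{-c/(4r)},\qquad\text{so that}\quad N^{16\eps r}\vartheta_0\le N^{-\eps}.
\end{equation}
Let $\mathcal E$ be the event that \eqref{eq:rig} holds, $\Gamma(H)\le N^\eps$, $\max|H_{ab}|\le N^{\eps-1/2}$, and all clusters have at most $M$ elements. A larger cluster would put $M+1$ eigenvalues in an interval of length $Mg$. By Lemma \ref{lem:over} and a union bound, $\pp[\mathcal E]\ge1-N^{-D}$ if $M$ is a large constant.

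Until the end of the proof of Theorem \ref{thm:sub} we condition on $H\in\mathcal E$. Constants may depend on $r,p,M$.

Obtain $H'$ from $H$ by replacing each entry $H_{ab}$, $a<b$, by an independent copy, independently with probability $q_0=\vartheta_0^2/N$. Then $H'$ has the law of $H$.

For a cluster $\C$, let $x_\C$ be its least eigenvalue and $U_\C$ the matrix with columns $u_i$, $i\in\C$. Put $\Omega_\C=|H-x_\C-\i/N|^{-1/2}$. For complex symmetric $V$ define
\[
\|V\|_*=\max_\C\|\Omega_\C V\Omega_\C\|_{\rm op}.
\]
Note that $\|E_{ab}\|_*\le2N^\eps$ and $\|V\|_*\le N\|V\|_{\rm op}$.

Take the circle, centered on the real axis, that crosses it at distance $g/2$ beyond each end of $\C$. For $j=0,1$ define, integrating over this circle,
\[
S_j(V)=-\frac1{2\pi\i}\oint(z-x_\C)^j\,U_\C^T(H+V-z)^{-1}U_\C\d z,\qquad h_\C(V)=x_\C+S_0^{-1/2}S_1S_0^{-1/2}.
\]
On the circle, $(H-z)^{-1}=\Omega_\C\Theta(z)\Omega_\C$ with $\|\Theta(z)\|_{\rm op}\le CN^\eps$. Hence the Neumann series converges on the ball $\|V\|_*<N^{-2\eps}$. It gives $\|S_0-1\|_{\rm op}\le CN^{-\eps}$ and $\|S_1\|_{\rm op}\le Cg$ there. So $h_\C$ is analytic on this ball, with $\|h_\C-x_\C\|_{\rm op}\le1/N$. Outside the ball we set $h_\C(V)=h_\C(0)$.

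For real $V$ in the ball, let $P$ be the spectral projection of $H+V$ defined by the circle. The columns of $PU_\C S_0^{-1/2}$ form an orthonormal basis of its range. Therefore the eigenvalues of $h_\C(V)$ are $\lambda_i(H+V)$, $i\in\C$.

Suppose that $V$ is the change caused by resampling each entry with probability at most $\vartheta^2/N$, the same for all entries, where $N^{-1/4}\le\vartheta\le\vartheta_0$. We claim that
\begin{equation}\label{eq:bern}
\|V\|_*\le\vartheta N^{3\eps}\quad\text{w.o.p.}
\end{equation}
The mean of $V$ is a multiple, at most $\vartheta^2/N$, of the off-diagonal part of $H$. Its $*$-norm is therefore $O(\vartheta^2)$. After a harmless truncation of the new entries at $N^{\eps-1/2}$, the matrix $\Omega_\C(V-\ee V)\Omega_\C$ is a sum of independent terms of norm $O(N^{2\eps-1/2})$, with total variance $O(\vartheta^2N^{4\eps})$. The matrix Bernstein inequality \cite{Tro} gives \eqref{eq:bern}.

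By Cauchy's estimate, w.o.p.\ $\|h_\C(H'-H)-h_\C(0)\|_{\rm op}\le CN^{5\eps-1}\vartheta_0\le g/4$. This proves Theorem \ref{thm:sub}(a).

\subsection{Fourier decay}

\begin{prop}\label{prop:decay}
Take at most $p$ distinct clusters, and for each of them a real symmetric matrix $\Xi_\C$ indexed by $\C$. Let $\xi$ be the largest modulus of an entry of these matrices, and put $f(V)=\sum_\C\tr\Xi_\C h_\C(V)$. If $N^{1+c/2}\le\xi\le N^{A+1}$, then $\ee\,\e^{\i f(H'-H)}$ is negligible, uniformly in these choices and in $H\in\mathcal E$.
\end{prop}

\begin{proof}
Define $\vartheta$ by
\begin{equation}\label{eq:theta}
(\xi/N)\,\vartheta^r=N^{5\eps r}.
\end{equation}
By \eqref{eq:par}, $N^{-1/4}\le\vartheta\le\vartheta_0$. Put $q=\vartheta^2/N\le q_0$. For $\|V\|_*\le N^{-2\eps}/2$, Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|D^lf(V)[B_1,\dots,B_l]|\le C_l(\xi/N)N^{2\eps l}\prod_{j\le l}\|B_j\|_*\qquad(l\ge1).
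\end{equation}

\emph{Step 1: differencing.} We perform the resampling in two rounds. The first has probability $(q_0-q)/(1-q)$ and changes $H$ by $V_0$. The second has probability $q$.

Give each pair $e=(a,b)$, $a<b$, an independent uniform label in $\{1,\dots,r\}$. Let $V_j$ be the change made in the second round to the entries with label $j$. Then $H'-H=V_0+V_1+\dots+V_r$. Given $V_0$ and the labels, the matrices $V_1,\dots,V_r$ are independent.

By \eqref{eq:bern} we may restrict to those $V_0$ for which $\|V_0\|_*\le\vartheta_0N^{3\eps}$, and for which $H+V_0$ has bounded norm and entries at most $N^{\eps-1/2}$. The proof of \eqref{eq:bern} then gives $\|V_j\|_*\le\vartheta N^{3\eps}$ w.o.p.\ for $j\ge1$. In this statement the labels are counted as random.

Let $V_j^0,V_j^1$ be conditionally independent copies of $V_j$. Applying the Schwarz inequality $r$ times bounds $|\ee\,\e^{\i f}|^{2^r}$, up to a negligible error, by
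\begin{equation}\label{eq:gowers}
\ee\exp\Big(\i\sum_{\alpha\in\{0,1\}^r}(-1)^{\alpha_1+\dots+\alpha_r}f\big(V_0+V_1^{\alpha_1}+\dots+V_r^{\alpha_r}\big)\Big).
\end{equation}

Expand $f$ around $V_0$ to a large fixed order. By \eqref{eq:cauchy}, the remainder is negligible w.o.p. The terms of order less than $r$ cancel in the alternating sum. The terms of order $r$ add up to
\[
T(\Delta_1,\dots,\Delta_r),\qquad T=D^rf(V_0),\qquad\Delta_j=V_j^0-V_j^1 .
\]
The higher terms form a polynomial $\mathcal P$ in the entries of the $V_j^0$ and $V_j^1$. By \eqref{eq:par}, \eqref{eq:theta} and \eqref{eq:cauchy}, w.o.p.\ $|\mathcal P|\le C(\xi/N)(\vartheta N^{5\eps})^{r+1}\le N^{-\eps}$.

We may therefore replace $\e^{\i\mathcal P}$ by a Taylor polynomial of large fixed degree. This is a sum of polynomially many monomials with polynomially bounded coefficients. It suffices to show, for each fixed degree, that $|\ee[\mathfrak m\,\e^{\i T(\Delta_1,\dots,\Delta_r)}\mid V_0,\text{labels}]|$ has negligible expectation for every monomial $\mathfrak m$ of that degree.

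\emph{Step 2: Gaussian domination.} Condition also on $V_j^0,V_j^1$ for $j<r$. The phase is then linear in $\Delta_r$. Put $t_e=N^{-1/2}T(\Delta_1,\dots,\Delta_{r-1},E_e)$. By \eqref{eq:theta} and \eqref{eq:cauchy}, w.o.p.
\[
|t_e|\le N^{10\eps r-1/2}\vartheta^{-1}\le N^{-1/5}\quad\text{for all }e .
\]
For small $t$ we have $|\hat\nu_o(t)|\le1-t^2/4$. So averaging over an entry $e$ with label $r$ that does not occur in $\mathfrak m$ produces a factor of modulus at most
\[
(1-q+q|\hat\nu_o(t_e)|)^2\le\exp(-qt_e^2/2).
\]
Only boundedly many entries occur in $\mathfrak m$, and $|\mathfrak m|\le1$ w.o.p. Hence, up to a negligible error, the expectation to be estimated is at most
\[
C\,\ee\exp\Big(-\frac q2\sum_{e\text{ has label }r}t_e^2\Big)=C\,\ee\,\e^{\i T(\Delta_1,\dots,\Delta_{r-1},\mathcal G_r)},\qquad\mathcal G_j:=\frac\vartheta N\sum_{e\text{ has label }j}\zeta_eE_e,
\]
where the $\zeta_e$ are independent standard Gaussians. The matrices $\mathcal G_j$ also satisfy \eqref{eq:bern}. We repeat the argument for $\Delta_{r-1},\dots,\Delta_1$ in turn. It remains to prove that $\ee\,\e^{\i T(\mathcal G_1,\dots,\mathcal G_r)}$ is negligible.

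\emph{Step 3: a diagonal part of $T$.} Choose $\C$ and $i,i'\in\C$ with $|(\Xi_\C)_{ii'}|=\xi$. Let $n=\lfloor N^\eps\rfloor$. By rigidity there are distinct eigenvectors $v_j^\beta$ of $H$, for $1\le j<r$ and $1\le\beta\le n$, with the following two properties. They belong to none of the chosen clusters. Their eigenvalues $\mu_j^\beta$ lie to the right of $\C$, within $N^{2\eps-1}$ of $x_\C$. Put $v_0^\beta=u_i$, $v_r^\beta=u_{i'}$ and
\[
F_j^\beta=v_{j-1}^\beta(v_j^\beta)^T+v_j^\beta(v_{j-1}^\beta)^T,\qquad1\le j\le r .
\]

We compute $D^rf(0)[F_1^{\beta_1},\dots,F_r^{\beta_r}]$, which is the coefficient of $s_1\cdots s_r$ in $f(\sum_js_jF_j^{\beta_j})$. These perturbations do not affect the other chosen clusters.

For $1\le j<r$, the reflection $v_j^\beta\mapsto-v_j^\beta$ fixes $H$ and $U_\C$. It changes the signs of $F_j^\beta$ and $F_{j+1}^\beta$ only. Consequently the coefficient of $\prod_{j\in J}s_j$ in $S_0$ or $S_1$, for $J\neq\emptyset$, vanishes unless $J=\{1,\dots,r\}$ and all the $\beta_j$ are equal.

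In that case let $w(z)=\prod_{j<r}(\mu_j^\beta-z)^{-1}$. The coefficient of $s_1\cdots s_r$ in $U_\C^T(H+V-z)^{-1}U_\C$ is
\[
\frac{(-1)^rw(z)}{(\lambda_i-z)(\lambda_{i'}-z)}\,(e_ie_{i'}^T+e_{i'}e_i^T).
\]
Passing to $h_\C$ multiplies this by $z-(\lambda_i+\lambda_{i'})/2$ under the contour integral. The residue theorem gives
\begin{equation}\label{eq:chain}
D^rf(0)[F_1^{\beta},\dots,F_r^{\beta}]=(-1)^{r+1}(\Xi_\C)_{ii'}\big(w(\lambda_i)+w(\lambda_{i'})\big).
\end{equation}
Both values of $w$ are positive. So the modulus of \eqref{eq:chain} is at least $\xi N^{(1-2\eps)(r-1)}$.

Let $\tilde F_j^\beta$ be the matrix that keeps only the entries of $F_j^\beta$ with label $j$. We claim that w.o.p., for all $\beta_1,\dots,\beta_r$,
\begin{equation}\label{eq:labels}
T(\tilde F_1^{\beta_1},\dots,\tilde F_r^{\beta_r})=r^{-r}D^rf(0)[F_1^{\beta_1},\dots,F_r^{\beta_r}]+O\big((\xi/N)N^{r+4\eps r}\vartheta_0\big).
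\end{equation}
To see this, expand $T(F_1^{\beta_1},\dots,F_r^{\beta_r})$ in the basis $E_{ab}$. There are at most $N^{2r}$ terms. Each is $O((\xi/N)N^{4\eps r-r})$, by \eqref{eq:cauchy} and delocalization.

The left side of \eqref{eq:labels} keeps those terms whose entries carry the right labels. Terms with a diagonal or repeated entry form a fraction $O(1/N)$ of all terms. Each other term is kept with probability $r^{-r}$. One label affects $O(N^{2r-2})$ terms, so McDiarmid's inequality bounds the deviation from the mean by $(\xi/N)N^{r+4\eps r-1/2}$ w.o.p. Finally, \eqref{eq:cauchy} with $l=r+1$ and the bound $\|F_j^\beta\|_*\le2N$ allow us to replace $V_0$ by $0$. This proves \eqref{eq:labels}.

\emph{Step 4: restriction.} For fixed $j$, the matrices $F_j^\beta$ are orthogonal for the Hilbert--Schmidt product and have squared norm $2$. Hence the coefficient vectors of the $\tilde F_j^\beta$ in the basis $E_e$ have Gram matrix at most the identity.

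Averaging $\e^{\i T}$ over $\mathcal G_j$ gives the exponential of minus one half of the conditional variance of $T$. By Bessel's inequality, this variance can only decrease if $\mathcal G_j$ is replaced by $(\vartheta/N)\sum_\beta\zeta_{j\beta}\tilde F_j^\beta$, with new independent standard Gaussians $\zeta_{j\beta}$. We make this replacement for each $j$ in turn, and then average over the $\zeta_{r\beta}$. By \eqref{eq:theta}, \eqref{eq:chain} and \eqref{eq:labels}, up to a negligible error
\[
\ee\,\e^{\i T(\mathcal G_1,\dots,\mathcal G_r)}\le\ee\exp\Big(-\frac12\sum_{\beta=1}^n\Big(a_\beta\prod_{j<r}\zeta_{j\beta}+\epsilon_\beta\Big)^2\Big).
\]
Here $|a_\beta|\ge1$, and w.o.p.\ $|\epsilon_\beta|\le CN^{11\eps r}\vartheta_0\le1/2$. Also w.o.p., a positive fraction of the $n$ independent products have modulus at least $1$. The right side is therefore negligible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sub}(b) and Corollary \ref{cor:weg}}

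\begin{proof}[Proof of Theorem \ref{thm:sub}(b)]
W.o.p.\ the product in question equals $\Psi(h)=\prod_j\tr\e^{\i\xi_jh_{\C_j}}$, evaluated at the matrices $h_\C=h_\C(H'-H)$. The function $\Psi$ is defined on a real vector space of dimension at most $pM^2$. It is bounded there, and extends to an entire function of exponential type $O(N^A)$. By the Paley--Wiener theorem, its Fourier transform is supported in a ball of radius $O(N^A)$.

Adding $s$ times the identity to $h_\C$ multiplies $\Psi$ by $\exp(\i s\sum_{j:\C_j=\C}\xi_j)$. So the support also lies in the set where $|\tr\Xi_\C|\ge N^{1+c}$ for the cluster $\C$ of the hypothesis.

Let $b$ be a Schwartz function with compactly supported Fourier transform, such that $b-1$ vanishes to high order at $0$. The matrices $h_\C(V)$ are bounded, so we may replace $\Psi(h)$ by $\Psi(h)b(h/N)$. The Fourier transform of this function has polynomially bounded $L^1$ norm. It is supported in the range covered by Proposition \ref{prop:decay}. Fourier inversion completes the proof.
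\end{proof}

When we apply Theorem \ref{thm:sub} to a function that is negligible outside $I_\kappa$, the indices outside the clusters may be ignored, by rigidity.

\begin{proof}[Proof of Corollary \ref{cor:weg}]
Let $j\ge0$ be a Schwartz function with $j\ge1$ on $[-1,1]$ and $\hat\jmath$ of compact support.

(a) By rigidity we may assume $|I|\le1/N$. Let $f$ be $j$ centered at $I$ and rescaled to width $|I|$. Put $K=N^{1+\eps/2}$. By Theorem \ref{thm:sub} with $l=1$, the expectation $\ee\tr(f-\Pi_Kf)(H)$ is negligible. W.o.p.\ $\sum_i|k_K(\lambda_i-x)|\le KN^{\eps/4}$ for all $x$. Therefore $|\tr(\Pi_Kf)(H)|\le CKN^{\eps/4}|I|$, and (a) follows.

(b) Put $\eta=N^{-1-\eps}$ and $K=N^{1+\eps/2}$. We bound the sum by $\sum_{i\ne i'}w(\lambda_i)j((\lambda_i-\lambda_{i'})/\eta)$ and evaluate it at the matrix $H'$ of Theorem \ref{thm:sub}, taken with $c=\eps/2$.

Distinct clusters remain at least $N^{-1-\eps/4}/2$ apart, so pairs from different clusters are negligible. Within a cluster, write $w$ and $j$ as Fourier integrals. The total frequency of each resulting term, including the subtracted terms $i=i'$, is the frequency coming from $w$. We may therefore replace $w$ by $\Pi_Kw$, and then bound it by $|k_K|*w$.

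Let $\eps'$ be very small. Lemma \ref{lem:over} and part (a) give $\ee[n_I(n_I-1)]\le N^{\eps'}(N|I|)^2$ for intervals $I$ in the bulk of length $\eta N^{\eps'}$. Covering the bulk by overlapping intervals of this length, we find for $x\in I_\kappa$
\[
\ee\sum_{i\ne i'}|k_K(\lambda_i-x)|\,j((\lambda_i-\lambda_{i'})/\eta)\le CN^{2+2\eps'}\eta=CN^{1-\eps+2\eps'}.
\]
Integrating against $w(x)$ proves (b).
\end{proof}

\section{Micro and mesoscopic frequencies}\label{sec:meso}

In this section we prove Theorem \ref{thm:meso}. Let $\omega_2<1/100$ be an exponent allowed by Theorem \ref{thm:gd} for matrices whose fourth moments exceed that of $H$ by at most $1$. Set
\[
\omega_1=\frac{\omega_2}{10p},\qquad c=\frac{\omega_1}{20},\qquad K=N^{1+c},\qquad\eta=N^{-2c},
\]
and write $X=X_\varphi$.

\subsection{Derivatives}

Suppose that $\Gamma(B)\le N^{c/2}$. For $0<y\le1/N$, the entries of $R=(B-x-\i y)^{-1}$ are at most $N^{c/2}/(Ny)$. Those of $R^2$ satisfy the same bound with an extra factor $1/y$. Hence the $j$th derivative of $\tr R$ in the direction $E_{ab}$ is at most $C_jy^{-1}(N^{c/2}/(Ny))^j$.

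The function $\varphi$ has an almost analytic extension $\tilde\varphi$, supported in $|y|\le2/K$, with $|\bar\partial\tilde\varphi|\le C_jK(K|y|)^{j+1}$. The Helffer--Sj\"ostrand formula gives
\begin{equation}\label{eq:crude}
\big|\partial_u^jX(B+uE_{ab})|_{u=0}\big|\le C_jKN^{3cj/2}.
\end{equation}
For arbitrary $B$, the same argument gives a bound that is polynomial in $N$.

Now suppose $\Gamma(B)\le N^{c/4}$. By \eqref{eq:stab}, the estimate \eqref{eq:crude} holds at $B+uE_{ab}$ for all $|u|\le\eta$. Choose $J$ so large that $\eta^JKN^{3cJ/2}\le1$. We compare $u\mapsto X(B+uE_{ab})$ with its Taylor polynomial of degree $J-1$, and use the equivalence of norms on polynomials of that degree. This yields
\begin{equation}\label{eq:interp}
\sup_{|u|\le\eta}|\partial_u^jX(B+uE_{ab})|\le C\eta^{-j}\Big(1+\max_{|l|\le J}\big|X\big(B+\tfrac{l\eta}JE_{ab}\big)\big|\Big),\qquad0\le j\le5 .
\end{equation}

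\subsection{Comparison}

Let $H$ be a Wigner matrix in the wide sense, and let $t=N^{-\omega}$ with $\omega\in\{\omega_1,\omega_2\}$. We match moments as in \cite{EYYb}.

Suppose that a standardized entry of $H$ has third and fourth moments $m_3,m_4$. Choose $a,b>0$ with $a-b=\e^{3t/2}m_3$ and $ab=m_4-m_3^2\ge1$. Let the corresponding standardized entry of $W$ take the values $a,-b,0$ with probabilities
\[
\frac1{a(a+b)},\qquad\frac1{b(a+b)},\qquad1-\frac1{ab}.
\]
This variable has mean $0$, variance $1$, third moment $a-b$ and fourth moment $(a-b)^2+ab$. So the standardized entries of $W_t$ and $H$ have the same first three moments, and their fourth moments differ by $O(t)$.

Let $\mathcal S_k$ be the set of sums of $k$ matrices $uE_{ab}$ with $|u|\le\eta$. Let $\mathcal W_0$ be a class of Wigner matrices in the wide sense, defined by fixed moment bounds. Let $\mathcal W_{k+1}$ be such a class containing all hybrids of $H$ and $W_t$ for $H\in\mathcal W_k$. Put
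\[
\mu_k=1+\sup\{\ee X(H+S)^p:H\in\mathcal W_k,\ S\in\mathcal S_k\}.
\]

Fix $H\in\mathcal W_k$ and $S\in\mathcal S_k$. Replace the entries of $H$ by those of $W_t$ one at a time. At each step, expand $X^l$, $l\le p$, to fourth order around the matrix in which the entry being replaced is zero.

W.o.p.\ the old and the new entry are at most $N^{c-1/2}$. Also w.o.p., \eqref{eq:interp} applies with $B$ equal to the current hybrid plus $S$, by \eqref{eq:stab}. The matrices on the right side of \eqref{eq:interp} are among those in the definition of $\mu_{k+1}$. So the $j$th derivative of $X^l$ has supremum over $|u|\le\eta$ with expectation at most $C\eta^{-j}\mu_{k+1}$. Summing over the $O(N^2)$ steps,
\begin{equation}\label{eq:lind}
|\ee X(H+S)^l-\ee X(W_t+S)^l|\le C(tN^{8c}+N^{15c-1/2})\mu_{k+1}\le CtN^{8c}\mu_{k+1}.
\end{equation}

First take $\omega=\omega_1$. We have $W_t+S=(W+\e^{t/2}S)_t$. Along the segment from $W$ to $W+\e^{t/2}S$, the eigenvectors stay delocalized w.o.p., by \eqref{eq:stab}. So first-order perturbation theory shows that each eigenvalue moves by at most $N^{c-1}$. The spectrum of $W+\e^{t/2}S$ thus lies in $\B(1/t)$ w.o.p., and \eqref{eq:tail} applies. With \eqref{eq:lind} this gives
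\[
\mu_k\le C_kN^{4p\omega_1}+C_kN^{-\omega_1/2}\mu_{k+1}.
\]
Since trivially $\mu_k\le(CN)^p$, a bounded number of iterations yields $\mu_0\le CN^{4p\omega_1}$. The moment bounds defining $\mathcal W_0$ were arbitrary and we may start the iteration at any $k$, so the same bound holds for $\mu_1$, for either value of $\omega$.

Now take $\omega=\omega_2$, $S=0$, and the given matrix $H$. The right side of \eqref{eq:lind} is $O(N^{-\omega_2+8c+4p\omega_1})$, which tends to zero. The off-diagonal entries of $W$ are identically distributed, so Theorem \ref{thm:gd} applies to $W_t$. This proves Theorem \ref{thm:meso}. \qed

\section{Gaussian divisible matrices}\label{sec:gd}

Let $f_k$ be the polynomial with $f_k(2\cos\theta)=2\cos k\theta$. It is bounded by an absolute constant on $|x|\le2+3k^{-2}$. Multiply it by a smooth cutoff supported there and equal to $1$ on $|x|\le2+2k^{-2}$, and keep the name $f_k$. Each derivative of $f_k$ is then bounded by a power of $k$. Define
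\[
Y_k(B)=\frac1k\Big(\tr f_k(B)-N\int f_k\rho\Big),\qquad Y=(Y_1,\dots,Y_d).
\]
Throughout this section $\tau$ is a small negative power of $N$ and $d=\lceil\tau^{-5}\rceil$. The cutoffs play no role on $\B(10/\tau)$.

The polynomials $f_k'/k$ are orthonormal with respect to $\rho$. For $x\in\B(10/\tau)$ we have $\sum_i|x_i-\gamma_i|\le C/\tau$. Hence, for the inner product defined by $|\cdot|$,
\begin{equation}\label{eq:gram}
\langle\nabla Y_j,\nabla Y_k\rangle=\frac2{Njk}\sum_if_j'(x_i)f_k'(x_i)=2\delta_{jk}+O(d^C/N).
\end{equation}

\subsection{Dependence on the initial data}

\begin{lem}\label{lem:traces}
Let $U$ be spectral with $|U|\le1$. There is a $\tau^{-1/2}$-Lipschitz function $\Phi:\rr^d\to[-1,1]$ such that $P_\tau U-\Phi(Y)$ is negligible on $\B(1/\tau)$.
\end{lem}
\begin{proof}
Let $U_d$ be the projection of $U$, in $L^2$ of the GOE, onto the polynomials of degree at most $d$. Then $P_\tau U_d$ is a spectral polynomial of degree at most $d$. It is therefore a function of the first $d$ power sums of the eigenvalues, and so of $Y$ on $\B(5/\tau)$.

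The Hermite expansion gives $\|P_{\tau/2}(U-U_d)\|_2\le\e^{-d\tau/4}$. By Lemma \ref{lem:har}, on $\B(5/\tau)$
\[
|P_\tau U-P_\tau U_d|\le\epsilon_N:=\exp(C\tau^{-3}-d\tau/4),
\]
and $\epsilon_N$ is negligible.

Let $x,y\in\B(1/\tau)$ and $v=Y(y)-Y(x)$. By \eqref{eq:gram}, the Jacobian $\mathcal J$ of $Y$ satisfies $1\le\mathcal J\mathcal J^T\le4$ on $\B(10/\tau)$. In particular the Euclidean norm $|v|$ is at most $4/\tau$. Follow the vector field $\mathcal J^T(\mathcal J\mathcal J^T)^{-1}v$ from $x$ for unit time. We reach a point $x'\in\B(5/\tau)$ with $Y(x')=Y(y)$ and $|x'-x|\le|v|$. Thus
\[
|P_\tau U(x)-P_\tau U(y)|\le\tau^{-1/2}|Y(x)-Y(y)|+2\epsilon_N .
\]
Take $\Phi(v)=\inf_{x\in\B(1/\tau)}\big(P_\tau U(x)+\tau^{-1/2}|v-Y(x)|\big)$, truncated to $[-1,1]$.
\end{proof}

\subsection{Stein's method for the traces}

Let $b_k=k^{-1}\int f_k''\rho$. Let $Z^s\in\rr^d$ have independent Gaussian coordinates, with means $(b_k+s\delta_{k4})/k$ and variances $(2+s\delta_{k2})/k$.

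\begin{lem}\label{lem:stein}
Let $W$ be a Wigner matrix in the wide sense whose off-diagonal entries are identically distributed. Let $s$ be the fourth cumulant of $\sqrt NW_{12}$. For Lipschitz $\Phi$,
\[
|\ee\Phi(Y(W))-\ee\Phi(Z^s)|\le Cd^CN^{-1/40}\operatorname{Lip}(\Phi).
\]
\end{lem}
\begin{proof}
Let $\mathcal L=\Delta-x\cdot\nabla$, in the coordinates $x$ given by the standardized entries. We compute $\ee\,\mathcal L(U(Y))$ in two ways, for a function $U$ on $\rr^d$ whose partial derivatives of orders $1$ to $5$ are bounded by $1$. By Duhamel's formula, derivatives of $Y_k$ of order at most $5$ in a direction $E_{ab}$ are always $O(d^C)$. We may therefore discard events of negligible probability.

Write $g[x,y]=(g(x)-g(y))/(x-y)$. Then
\[
\mathcal L\tr f=\frac1N\sum_{i,j}f'[\lambda_i,\lambda_j]+\frac1N\sum_if''(\lambda_i)-\sum_i\lambda_if'(\lambda_i).
\]
The Chebyshev recursion gives $2\int f_k'[x,y]\rho(y)\d y-xf_k'(x)=-kf_k(x)$. Expand the empirical measure around $N\rho$. The terms of order $N$ cancel, and on $\B(1/\tau)$ we get $\mathcal LY_k=b_k-kY_k+O(d^C/N)$. With \eqref{eq:gram},
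\begin{equation}\label{eq:L1}
\ee\,\mathcal L(U(Y))=\ee\sum_k\big(2\partial_k^2U+(b_k-kY_k)\partial_kU\big)(Y)+O(d^C/N).
\end{equation}

For the second computation, let $\partial_{ab}$ be the derivative in the direction $E_{ab}$, and let $s_3$ be the third cumulant of $\sqrt NW_{12}$. The cumulant expansion gives
\begin{equation}\label{eq:L2}
\ee\,\mathcal L(U(Y))=-\sum_{a<b}\ee\Big[\frac{s_3}{2N^{3/2}}\partial_{ab}^3U(Y)+\frac s{6N^2}\partial_{ab}^4U(Y)\Big]+O(d^CN^{-1/2}).
\end{equation}
For $a\ne b$ and small $u$, with $f_k$ denoting the polynomial,
\[
Y_k(W+uE_{ab})-Y_k(W)=-\frac1{2\pi\i k}\oint f_k'(z)\log\big((1+uR_{ab})^2-u^2R_{aa}R_{bb}\big)\d z .
\]
We integrate over the rectangle with corners $\pm(2+d^{-2})\pm\i d^{-2}$, on which $f_k'=O(d^C)$.

On this contour, w.o.p.\ $R_{ab}=\delta_{ab}m_{\rm sc}+O(\epsilon)$ with $\epsilon=d^CN^{-1/3}$. For $|\Im z|\ge N^{-1/3}$ this is \eqref{eq:ll}. It extends to the rest of the vertical sides because $\|R'\|_{\rm op}\le Cd^4$ there. We allow the constant $C$ in $\epsilon$ to increase.

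The substitution $z=-m_{\rm sc}-1/m_{\rm sc}$ shows that $(2\pi\i k)^{-1}\oint f_k'm_{\rm sc}^n\d z=(-1)^n\delta_{kn}$ for $n\ge1$. Expanding the logarithm in $u$, we find
\[
\partial_{ab}^2Y_k=2\delta_{k2}+O(\epsilon),\qquad\partial_{ab}^4Y_k=12\delta_{k4}+O(\epsilon).
\]
We also find that, up to $O(\epsilon^2)$, each of $\partial_{ab}Y_k$ and $\partial_{ab}^3Y_k$ is a contour integral of $R_{ab}$ against a function that does not depend on $a,b$.

By the chain rule, $\partial_{ab}^3U(Y)$ has the same form. Since $|\sum_{a<b}R_{ab}|\le N\|R\|_{\rm op}\le CNd^2$, the third-order terms in \eqref{eq:L2} contribute $O(d^CN^{-1/6})$. Likewise $\partial_{ab}^4U(Y)=12(\partial_4U+\partial_2^2U)(Y)+O(\epsilon)$. Comparing \eqref{eq:L1} and \eqref{eq:L2},
\[
\ee\,\mathcal AU(Y)=O(d^CN^{-1/7}),\qquad\mathcal A=\sum_k\big((2+s\delta_{k2})\partial_k^2+(b_k+s\delta_{k4}-ky_k)\partial_k\big).
\]

The operator $\mathcal A$ generates an Ornstein--Uhlenbeck process whose invariant law is that of $Z^s$. Let $\operatorname{Lip}(\Phi)=1$, and let $\tilde\Phi$ be $\Phi$ mollified at scale $N^{-1/40}$. The function
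\[
U=-\int_0^\infty\big(\e^{u\mathcal A}\tilde\Phi-\ee\tilde\Phi(Z^s)\big)\d u
\]
solves $\mathcal AU=\tilde\Phi-\ee\tilde\Phi(Z^s)$. Its derivatives of orders $1$ to $5$ are $O(N^{1/10})$, because each derivative gains a factor at most $\e^{-u}$. Since $1/7-1/10>1/40$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gd}}

Put $\tau=t^4$ and $W'=W_{t-\tau}$, so that $W_t$ has the law of $W'_\tau$. The fourth cumulant $s$ of $W'$ is bounded and satisfies $s\ge-2+t$. It suffices to argue along subsequences on which $s$ converges, say to $s_\infty$.

Let $L(y_2,y_4)$ be the density of the law of $Z^s$ with respect to that of $Z^0$. For $\varrho>0$ let $L_\varrho=L\,\chi(y_2/\varrho)\chi(y_4/\varrho)$. Take $\varrho_N=\sqrt{c_1\log N}$, where $c_1$ is so small that $L_{\varrho_N}$ has supremum and Lipschitz constant at most $N^{1/400}$ for all small $\omega$. Then $\ee(L-L_{\varrho_N})(Z^0)\le N^{-c_0}$, where $c_0\in(0,1/100)$ does not depend on $\omega$.

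Let $U$ and $\Phi$ be as in Lemma \ref{lem:traces}. We apply Lemma \ref{lem:stein} first to $W'$ and then to $G$. With errors $O(N^{-c_0})$,
\[
\ee U(W_t)\approx\ee\Phi(Z^s)\approx\ee[\Phi L_{\varrho_N}](Z^0)\approx\ee\big[P_\tau U(G)\,L_{\varrho_N}(Y(G))\big]=\ee[U(G)\Lambda(G)],
\]
where $\Lambda=P_\tau(L_{\varrho_N}\circ Y)$.

Let $\Psi$ be a polynomial of degree at most $p$, and write $X=X_\varphi$. By \eqref{eq:tail} we may truncate $X$ at $t^{-4}$. This costs a factor $t^{-4p}$ in the error. So for small $\omega$
\begin{equation}\label{eq:transfer}
\ee\Psi(X(W_t))=\ee[\Psi(X)\Lambda]+o(1).
\end{equation}
From here on all random variables are evaluated at $G$. We must bound the right side for $\Psi=x^p$. We must also show that it tends to zero when $\sigma(\varphi)\to\infty$ and $\ee\Psi(\zeta)=0$.

\emph{The case $s_\infty>-2$.} For some $\delta\in(0,1)$, the quantity $\ee L(Z^0)^{1+\delta}$ is bounded. By Lemma \ref{lem:stein} and the contractivity of $P_\tau$, so is $\|\Lambda\|_{1+\delta}$. H\"older's inequality and Theorem \ref{thm:goe}(a) give the required bound.

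For fixed $\varrho$, Lemma \ref{lem:stein} shows that $\limsup_N\|L_{\varrho_N}(Y)-L_\varrho(Y)\|_1$ tends to $0$ as $\varrho\to\infty$. The Hermite expansion gives
\begin{equation}\label{eq:cont}
\|P_\tau U-U\|_2\le\sqrt\tau\,\|\nabla U\|_2 ,
\end{equation}
which we apply to $U=L_\varrho\circ Y$. It follows that $\limsup_N\|\Lambda-L_\varrho(Y)\|_1\to0$ as $\varrho\to\infty$. By interpolation the same holds in $L^{1+\delta/2}$. Finally, if $\sigma(\varphi)\to\infty$ and $\ee\Psi(\zeta)=0$, then $\ee[\Psi(X)L_\varrho(Y)]\to0$ by the independence in Theorem \ref{thm:goe}(a).

\emph{The case $s_\infty=-2$.} This case occurs for random signs. Put $a=1+s/2\ge t/2$. Then $L=g_a(y_2)\ell(y_4)$, where $\ell$ is the exponential of an affine function with bounded coefficients and
\[
g_a(y)=a^{-1/2}\exp\Big(-\frac{1-a}{2a}(y-b_2/2)^2\Big).
\]
The variables $Y_2,Y_4$ are sub-Gaussian with bounded means, and $\|\nabla(L_{\varrho_N}\circ Y)\|_2\le C/t$. So \eqref{eq:cont} gives $\|\Lambda-L(Y)\|_2\to0$.

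We now widen the peak $g_a$ by moving eigenvalues that $\varphi$ does not see. Choose $v\in C_c^\infty((2-\kappa,2))$ with $\int xv(x)\rho(x)\d x=1$, and let $\mathcal V=N^{-1}\sum_iv(\lambda_i)\partial_{\lambda_i}$. The flow of $\mathcal V$ leaves $X$ unchanged. Changing variables along this flow in the eigenvalue density gives
\[
\ee[\Psi(X)\,\mathcal VU]=\ee[\Psi(X)\,U\mathcal D],\qquad\mathcal D=\frac12\sum_i\lambda_iv(\lambda_i)-\frac1{2N}\sum_{i,j}v[\lambda_i,\lambda_j]-\frac1{2N}\sum_iv'(\lambda_i),
\]
for smooth bounded spectral $U$. Taking $\Psi=U=1$ shows that $\ee\mathcal D=0$. Moreover $\mathcal D$ has bounded Lipschitz constant for $|\cdot|$, so all its moments are bounded. We also have $\mathcal VY_4=O(1)$, and $\mathcal VY_2=1+O(1/N)$ in every $L^q$.

Fix $a_0\in(0,1/2]$. The integral of $\sqrt{1-a}\,g_a$ does not depend on $a$. Hence, for large $N$,
\[
\sqrt{1-a}\,g_a-\sqrt{1-a_0}\,g_{a_0}=u',\qquad|u(y)|\le C\exp\big(-(y-b_2/2)^2/(4a_0)\big).
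\]
Take $U=u(Y_2)\ell(Y_4)$. Since $Y_2$ has a Gaussian limit and $|u'|\le Ct^{-1/2}$, we obtain
\[
\big|\ee[\Psi(X)u'(Y_2)\ell(Y_4)]\big|\le C\|\Psi(X)\|_2\big(a_0^{1/8}+o(1)\big).
\]
So at this cost we may replace $\sqrt{1-a}\,g_a$ by the fixed bounded function $\sqrt{1-a_0}\,g_{a_0}$. Taking $a_0=1/2$ gives the bound for $\Psi=x^p$. If $\sigma(\varphi)\to\infty$ and $\ee\Psi(\zeta)=0$, then $\ee[\Psi(X)g_{a_0}(Y_2)\ell(Y_4)]\to0$ by Theorem \ref{thm:goe}(a). We conclude by letting $a_0\to0$. \qed

\section{Estimates for the GOE}\label{sec:goe}

\subsection{Cumulants}

An \emph{orthogonal ensemble} is a law on $\rr^N$ with density proportional to $\prod_{i<j}|x_i-x_j|\prod_iw(x_i)$, where $w$ is a probability density with finite moments. Its cluster function $T_N$ is the symmetric function such that
\begin{equation}\label{eq:cov}
\Cov\Big(\sum_if(x_i),\sum_ig(x_i)\Big)=\frac12\iint(f(x)-f(y))(g(x)-g(y))T_N(x,y)\d x\d y .
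\end{equation}

\begin{lem}\label{lem:cum}
For every orthogonal ensemble, $T_N\ge0$ almost everywhere. If $|\varphi|\le1$, the cumulants $\kappa_n$ of $\sum_i\varphi(x_i)$ satisfy $|\kappa_n|\le n!\,(4/\pi)^{n-2}\kappa_2$ for $n\ge2$.
\end{lem}
\begin{proof}
We use Purbhoo's theorem \cite[Theorem 1.1]{Pur}. It says that if the maximal minors $\Delta_J$ of a real $m\times N$ matrix of rank $N$ are nonnegative, then $\sum_{|J|=N}\Delta_J\prod_{j\in J}z_j$ does not vanish when all the $z_j$ lie in the open upper half-plane. By homogeneity, the same holds for the open right half-plane.

Apply this to the Vandermonde matrix of $m$ independent samples $y_j$ from $w$, arranged in increasing order. Take $z_j=\e^{z\varphi(y_j)}$ with $|\Im z|<\pi/2$, and divide by the value at $z=0$. By the strong law for $U$-statistics and Vitali's theorem, the quotient converges locally uniformly, as $m\to\infty$, to
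\[
\mathcal M(z)=\ee\exp\Big(z\sum_i\varphi(x_i)\Big).
\]
By Hurwitz's theorem, $\mathcal M$ has no zeros in the strip $|\Im z|<\pi/2$.

The measure on sets $J$ with weights $\Delta_J$ has a stable generating polynomial, so distinct sites are negatively correlated \cite{BBL}. In the limit, the numbers of points in disjoint Borel sets have nonpositive covariance. This means that $T_N\ge0$.

The rest follows \cite{EF}. Let $u=\log\mathcal M$ and $v=\Re u$. Then $v(x+\i y)\le v(x)$. On the part of the strip where $|\Re z-x|<1$, the harmonic function $v(x)+N-v(z)$ is nonnegative. By Harnack's inequality, $v(z)-v(\Re z)$ is bounded below on every smaller strip.

Fix $y\in(0,\pi/4)$. On $0\le\Im z\le y$, the harmonic function $v(z)-v(\bar z+2\i y)$ is bounded below. It is nonnegative on the lower boundary and zero on the upper one. Hence it is nonnegative throughout. Differentiating at the upper boundary gives $\Im u'(x+\i y)\ge0$.

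The function $u'(z)=\sum_n\kappa_{n+1}z^n/n!$ has real coefficients. For $r<\pi/4$ and $n\ge1$,
\[
\frac{\kappa_{n+1}r^n}{n!}=\frac2\pi\int_0^\pi\Im u'(r\e^{\i\theta})\sin n\theta\d\theta .
\]
Since $|\sin n\theta|\le n\sin\theta$, the right side is at most $n\kappa_2r$ in modulus. Let $r\to\pi/4$.
\end{proof}

Summing the cumulant series, we find for every orthogonal ensemble and $|z|\le1/2$
\begin{equation}\label{eq:mgf}
\log\mathcal M(z)=\kappa_1z+\tfrac12\kappa_2z^2+O(\kappa_2|z|^3).
\end{equation}

\subsection{The cluster function}

Let $n(x)=NF(x)$ and $s(u)=\sin(\pi u)/(\pi u)$, and put
\[
\Upsilon(u)=s(u)^2+s'(u)\Big(\frac12\operatorname{sgn}u-\int_0^us\Big).
\]
This is the limiting cluster function of the GOE. It satisfies $\Upsilon(u)=(\pi u)^{-2}+O(|u|^{-3})$ at infinity, and $\int\Upsilon(u)\e^{2\pi\i\tau u}\d u=1-\mathsf K(\tau)$; see \cite[Chapter 7]{Meh}.

\begin{lem}\label{lem:kernel}
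For the GOE, uniformly for $x,y\in I_{\kappa/2}$,
\[
T_N(x,y)=n'(x)n'(y)\Upsilon(n(x)-n(y))+O\Big(\frac1{|x-y|+1/N}\Big).
\]
\end{lem}
\begin{proof}
Let $\psi_k$ be the orthonormal Hermite functions for the weight $\e^{-Nx^2/2}$. We use the exact formulas of \cite[Chapter 7]{Meh}; see also \cite[Section 8]{LS}. For either parity of $N$,
\begin{gather*}
T_N(x,y)=S_N(x,y)S_N(y,x)-\partial_yS_N(x,y)\Big(\int_x^yS_N(v,x)\d v-\frac12\operatorname{sgn}(y-x)\Big),\\
S_N(x,y)=K_N(x,y)+\psi_{N-1}(x)r_N(y),\qquad K_N(x,y)=\frac{\psi_N(x)\psi_{N-1}(y)-\psi_{N-1}(x)\psi_N(y)}{x-y},
\end{gather*}
where $r_N$ is an antiderivative of $N\psi_N/2$. The functions $S_N(x,x)$ and $K_N(x,x)$ are the eigenvalue densities of the GOE and the GUE. Both equal $N\rho(x)+O(1)$ in the bulk \cite{FFG,GFF}.

By the full Plancherel--Rotach expansion \cite{Dei}, on $I_{\kappa/2}$
\[
\psi_{N-j}=\Re(a_j\e^{\i\pi n})+O(N^{-2})\quad\text{in }C^2,\qquad j=0,1,
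\]
with amplitudes $a_j$ that are bounded in $C^3$.

Insert this in $K_N$ and put $u=n(x)-n(y)$. The coefficient of $\e^{\i\pi(n(x)+n(y))}$ in the numerator vanishes at $x=y$. The coefficient of $\e^{\i\pi u}$ is purely imaginary there. Moreover $(x-y)^{-1}-n'(x)/u$ is smooth and does not depend on $N$. Therefore
\begin{equation}\label{eq:K}
K_N(x,y)=\alpha(y)n'(x)s(u)+\Re\big(b(x,y)\e^{\i\pi n(x)}\big)+\epsilon(x,y),\qquad\alpha=-\pi\Im(a_0\bar a_1).
\end{equation}
Here $b$ and $\partial_xb$ are $O(1)$, $\epsilon=O(1/N)$, and $\partial_yb$ and $\partial_y\epsilon$ are $O(N)$.

Setting $x=y$ gives $\alpha=1+O(1/N)$. In particular $|a_1|$ is bounded below, so $|\psi_{N-1}|\ge c$ at some point. Comparing the two densities at that point shows that $r_N=O(1)$ there. Integration by parts extends this bound to all of $I_{\kappa/2}$. Hence $S_N$ also has the form \eqref{eq:K}, and so
\begin{gather*}
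S_N(x,y)=n'(x)s(u)+O(1),\qquad\partial_yS_N(x,y)=-n'(x)n'(y)s'(u)+O(N),\\
\int_x^yS_N(v,x)\d v=-\int_0^us+O(1/N).
\end{gather*}
The last estimate follows by one more integration by parts. Each of $s(u)$, $s'(u)$ and $\frac12\operatorname{sgn}u-\int_0^us$ is $O(1/(1+|u|))$. Multiplying out gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:goe}}

(b) The estimate for $m(\varphi)$ follows from the asymptotics of the density quoted above.

Let $g$ be smooth, equal to $1$ on $I_\kappa$ and supported in $I_{\kappa/2}$. Since $T_N\ge0$, formula \eqref{eq:cov} gives
\begin{equation}\label{eq:far}
\iint_{I_\kappa\times I_{\kappa/2}^c}T_N\le\Var\tr g(G)\le C .
\end{equation}
We may therefore restrict \eqref{eq:cov} to $I_{\kappa/2}^2$, with an error $O(1)$. By Plancherel's theorem,
\begin{equation}\label{eq:DN}
\iint_{\rr^2}\frac{(\varphi(x)-\varphi(y))^2}{(x-y)^2+N^{-2}}\d x\d y=\int N(1-\e^{-|\xi|/N})|\hat\varphi(\xi)|^2\d\xi\asymp D_N(\varphi).
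\end{equation}
By the Schwarz inequality, the error term in Lemma \ref{lem:kernel} contributes $O(D_N^{1/2})$ to the variance.

In the main term, change variables to $F(x),F(y)$ and extend the integral to $\rr^2$ at a cost $O(1)$. Plancherel's theorem turns it into $Q_N(\varphi)$. Since $\mathsf K(\tau)\asymp\min(|\tau|,1)$, we have $Q_N(\varphi)\asymp D_N(\varphi\circ F^{-1})$. The map $F$ is bi-Lipschitz on $I_{\kappa/2}$, so \eqref{eq:DN} gives $1+Q_N\asymp1+D_N$. This proves (b).

(a) The exponential moment bound and the convergence to $\zeta$ follow from \eqref{eq:mgf}. It remains to prove independence.

Let $\sigma=\sigma(\varphi)\to\infty$, and let $g$ be a linear combination of $g_1,g_2$. Pass to a subsequence along which $(X_\varphi(G),\tr g(G)-\ee\tr g(G))$ converges in law to a pair $(\zeta,Z)$. Every fixed exponential moment converges as well, by \eqref{eq:mgf} and Gaussian concentration.

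For $u\in\rr$, the GOE reweighted by $\e^{u\tr g}$ is again an orthogonal ensemble. The variance of $X_\varphi$ under this law converges to a positive number $v(u)$. By \eqref{eq:mgf}, the variable $\zeta$ is Gaussian under the reweighted limit law. Thus
\[
\log\ee\,\e^{\theta\zeta+uZ}=\log\ee\,\e^{uZ}+\theta\mu(u)+\tfrac12\theta^2v(u)\qquad(\theta,u\in\rr)
\]
for some function $\mu$. H\"older's inequality gives, for every $q>1$,
\[
\ee\,\e^{\theta\zeta+uZ}\le C_{q,u}(\ee\,\e^{q\theta\zeta})^{1/q},\qquad\ee\,\e^{\theta\zeta}\le C_{q,u}(\ee\,\e^{q\theta\zeta+uZ})^{1/q}.
\]
Letting $\theta\to\infty$ and then $q\to1$, we find $v(u)=1$. The function $\log\ee\,\e^{uZ}+\theta\mu(u)$ is then convex in $u$ for every real $\theta$. This forces $\mu$ to be affine, so $\mu(u)=u\Cov(\zeta,Z)$.

Finally, by \eqref{eq:far}, Lemma \ref{lem:kernel} and the Schwarz inequality, for every $\delta>0$
\[
|\Cov(\tr\varphi(G),\tr g(G))|\le C+C\iint_{I_{\kappa/2}^2}\frac{|\varphi(x)-\varphi(y)|}{|x-y|+1/N}\d x\d y\le C(\delta D_N)^{1/2}+C/\delta .
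\]
Since $D_N\le C\sigma^2$, we get $\Cov(\zeta,Z)=0$. The joint Laplace transform therefore factorizes, for every $g$. \qed

\section{Proof of main theorems}\label{sec:main}

\begin{thm}\label{thm:all}
Fix a Wigner matrix $H$, an even integer $p$, and $A>0$. The pairs $(H,\varphi)$, where $\varphi\in\F$ satisfies condition (i) of Theorem \ref{thm:main} with this $A$, are $p$-normal.
\end{thm}

\begin{proof}
Write $\sigma=\sigma(\varphi)$.

\emph{Step 1: cutting off very high frequencies.} Let $A'$ be large and $\delta=N^{1-A'}$. Up to a negligible error, $|\varphi-\Pi_{N^{A'}}\varphi|\le C\osc_\delta\varphi$. On an interval of length $\delta$, the supremum of $\osc_\delta\varphi$ is at most twice the infimum of $\osc_{2\delta}\varphi$. So Corollary \ref{cor:weg}(a) gives
\[
\ee\tr(\osc_\delta\varphi)(H)\le CN^2\int\osc_{2\delta}\varphi\le CN^{A+2}\delta^{1/A}.
\]
This trace is always at most $2N$. Its $L^p$ norm therefore tends to zero if $A'$ is large. The same holds for $G$. We may thus assume that $\hat\varphi$ is supported in $[-2N^{A'},2N^{A'}]$.

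\emph{Step 2: splitting.} Let $c<1/4$ be given by Theorem \ref{thm:meso} for the exponent $4p$, small enough to serve for both $H$ and $G$. For $N^{1+c/2}\le K\le N^{1+c}/(100p)$, write $\varphi=\varphi_\lo+\varphi_\md+\varphi_\hi$ with
\[
\varphi_\lo=\Pi_K\varphi,\qquad\varphi_\hi=\varphi-\Pi_{10pK}\varphi .
\]
By the pigeonhole principle we can choose $K$ so that $D_N(\varphi_\md)\le CD_N(\varphi)/\log N$. Theorem \ref{thm:meso} applies to $\varphi_\lo$ and $\varphi_\md$. Together with Theorem \ref{thm:goe}(b), it gives
\begin{equation}\label{eq:mid}
\|\tr\varphi_\md(H)-m(\varphi_\md)\|_p\le C+C\sigma/\sqrt{\log N}.
\end{equation}
Put $v=N\int\varphi_\hi^2\rho$. By Theorem \ref{thm:goe}(b), both $\sigma(\varphi_\lo)^2$ and $N\int\varphi_\hi^2$ are $O(1+\sigma^2)$.

\emph{Step 3: a moment formula.} Apply Theorem \ref{thm:sub} with threshold $N^{1+c/2}$, upper frequency $N^{A'+1}$, up to $4p$ factors, and $D$ large. We evaluate all statistics at $H'$. Let
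\[
X_\lo=\tr\varphi_\lo(H')-m(\varphi_\lo),\qquad Z_\C=\sum_{i\in\C}\varphi_\hi(\lambda_i'),\qquad\mathcal S=\sum_\C Z_\C^2 ,
\]
where we set $Z_\C=0$ off $\mathcal E$.

For $a+b\le p$, expand $X_\lo^a(\tr\varphi_\hi(H'))^b$ as a sum over clusters, and write each function as a Fourier integral. Suppose that a cluster carries exactly one factor $\varphi_\hi$. Its total frequency is then at least $10pK-2pK\ge N^{1+c/2}$, so the term has negligible expectation.

In the remaining terms, the $b$ factors $\varphi_\hi$ are partitioned among distinct clusters in groups of size at least two. Since $|Z_\C|\le C$, the pairings contribute $(\ee\zeta^b)\mathcal S^{b/2}$ to leading order. Everything else is $O((1+\mathcal S)^{(b-1)/2})$. Hence
\begin{equation}\label{eq:wick}
\ee\big[X_\lo^a(\tr\varphi_\hi(H'))^b\big]=\ee\zeta^b\;\ee\big[X_\lo^a\mathcal S^{b/2}\big]+O\big(\ee\big[|X_\lo|^a(1+\mathcal S)^{(b-1)/2}\big]\big)+o(1),
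\end{equation}
where the middle error term is absent for $b=0$.

The same expansion applies to any bounded function $\psi$ that is negligible outside the bulk and has frequencies in $K\le|\xi|\le N^{A'+1}$. Bounding the square of a cluster sum by $M$ times the sum of the squares, we get
\begin{equation}\label{eq:ros}
\|\tr\psi(H')\|_{4p}^2\le C+C\|\tr\psi^2(H')\|_{2p}.
\end{equation}

\emph{Step 4: concentration of $\mathcal S$.} Let $\mathcal T=\tr\varphi_\hi^2(H')$. Write $\varphi_\hi^2=\psi_0+\psi_1$, where $\psi_0=\Pi_K(\varphi_\hi^2)$. We have $N\int\psi_0\rho=v+O(1)$ and $N\int\psi_0^2\le C(1+\sigma^2)$. Theorems \ref{thm:meso} and \ref{thm:goe}(b) give
\[
\|\tr\psi_0(H')-v\|_{2p}\le C(1+\sigma),\qquad\|\tr\psi_0^2(H')\|_{2p}\le C(1+\sigma^2).
\]
Now apply \eqref{eq:ros} to $\psi_1$, using $\psi_1^2\le C\varphi_\hi^2+2\psi_0^2$. We obtain $\|\mathcal T-v\|_{2p}\le C(1+\sigma)+C\|\mathcal T\|_{2p}^{1/2}$, and therefore
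\[
\|\mathcal T-v\|_{2p}\le C(1+\sigma).
\]

Next, $\mathcal S\le M\mathcal T$. Up to a negligible error, $|\mathcal S-\mathcal T|$ is at most $M$ times the sum of $\varphi_\hi^2(\lambda_i')$ over clusters with more than one element. Each such $\lambda_i'$ has another eigenvalue within $2g\le N^{-1-\eps/2}$. By Corollary \ref{cor:weg}(b),
\[
\|\mathcal S-\mathcal T\|_1\le CN^{-\eps/4}(1+\sigma^2).
\]
Interpolating, we find that $\|\mathcal S\|_p\le C(1+\sigma^2)$ in general, and that $\|\mathcal S-v\|_p=o(\sigma^2)$ if $\sigma\to\infty$.

\emph{Step 5: conclusion.} Let $\tilde m=m(\varphi_\lo)+m(\varphi_\md)$. By \eqref{eq:mid}, \eqref{eq:wick} and Step 4,
\[
\|\tr\varphi(H)-\tilde m\|_p\le C(1+\sigma).
\]
Suppose now that $\sigma\to\infty$. Theorem \ref{thm:meso} gives $\ee X_\lo^a=\sigma(\varphi_\lo)^a\,\ee\zeta^a+o(\sigma^a)$. This is seen by considering separately the subsequences on which $\sigma(\varphi_\lo)$ diverges and those on which it stays bounded. The binomial theorem and \eqref{eq:wick} then give
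\[
\ee(\tr\varphi(H)-\tilde m)^j=\big(\sigma(\varphi_\lo)^2+v\big)^{j/2}\,\ee\zeta^j+o(\sigma^j),\qquad j\le p .
\]
These conclusions also hold for $H=G$, with the same $\tilde m$ and $v$. They show that $\tilde m=m(\varphi)+O(1+\sigma)$ in general. When $\sigma\to\infty$, they show that $\tilde m=m(\varphi)+o(\sigma)$ and $\sigma(\varphi_\lo)^2+v=(1+o(1))\sigma^2$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:goe}(b) and the method of moments, it suffices to prove $p$-normality for every $p$. Under (i) this is Theorem \ref{thm:all}.

Under (ii) we use the reverse heat flow \cite[Proposition 4.1]{ESY}; see also \cite[Section 9.1]{LS}. Given $J$ and small $t$, it provides standardized laws with uniformly bounded moments whose Ornstein--Uhlenbeck evolutions at time $t$ are within $C_Jt^J$ of $\nu_o$ and $\nu_d$ in total variation. Take $t=N^{-\omega}$ and $J$ large. Then the law of $H$ is within $N^{-p-1}$ in total variation of that of a matrix $W_t$ as in Theorem \ref{thm:gd}. Since $|X_\varphi|\le2N$, that theorem completes the proof.
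\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:holder}]
A multiple of $\varphi$ lies in $\F$, for some $\kappa$, and satisfies (i). If $\varphi\notin H^{1/2}$, apply Theorem \ref{thm:main}.

If $\varphi\in H^{1/2}$, choose mollifications $\varphi_j$ such that $\delta_j=\sup|\varphi-\varphi_j|+\|\varphi-\varphi_j\|_{H^{1/2}}$ tends to $0$. Theorem \ref{thm:all}, applied to $(\varphi-\varphi_j)/\delta_j$, gives $\limsup_N\Var\tr(\varphi-\varphi_j)(H)\le C\delta_j^2$. The CLT for smooth functions \cite{Shc} then shows that $\N_N(\varphi)$ converges to a Gaussian of variance $V_H(\varphi)$.

The variances converge as well, because the fourth moments are bounded by Theorem \ref{thm:all}. Finally, $V_H(\varphi)>0$ by \eqref{eq:V}, since $\varphi$ is not a quadratic polynomial on $[-2,2]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DE}]
By Theorems \ref{thm:main} and \ref{thm:goe}(b), it suffices to show that $\sigma(\varphi)^2\sim\Sigma_\varphi(N)/(2\pi^2)$. Lemma \ref{lem:kernel} and the asymptotics of $\Upsilon$ give
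\[
T_N(x,y)=\frac1{\pi^2((x-y)^2+N^{-2})}+O\Big(\frac{N^2}{(1+N|x-y|)^3}+\frac1{|x-y|+1/N}\Big).
\]
By \eqref{eq:far}, \eqref{eq:DN} and Plancherel's theorem,
\[
\sigma(\varphi)^2=\frac{\Sigma_\varphi(N)}{2\pi^2}+O\Big(\int_0^\infty\min\Big(\frac uN,\frac Nu\Big)^{1/2}\d\Sigma_\varphi(u)\Big)+O(1+D_N^{1/2}).
\]
The integral is at most
\[
C\sum_{j\in\mathbb Z}2^{-|j|/2}\big(\Sigma_\varphi(2^{j+1}N)-\Sigma_\varphi(2^jN)\big).
\]
By slow variation, each difference is $o(\Sigma_\varphi(N))$, and is at most $C2^{|j|/4}\Sigma_\varphi(N)$. So the sum is $o(\Sigma_\varphi(N))$ by dominated convergence. The same bound gives $D_N=O(\Sigma_\varphi(N))$, and the claim follows.
\end{proof}

\end{document}
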